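\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\ranking}{\textsc{Ranking}}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathrm R}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\tar}{\mathrm{tar}}
\newcommand{\debt}{\mathrm{debt}}

\title{Ranking Beats $1-1/e$ on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\ranking{} orders the vertices of a graph uniformly at random and, following this order, matches each free vertex to its first free neighbor. We prove that its approximation ratio on general graphs is at least $0.635>1-1/e$. The best previous bound, both for \ranking{} and for oblivious matching on general graphs, was $0.560$, due to Derakhshan and Yu. Our guarantee holds even against the maximum fractional matching, where no algorithm can exceed $2/3$. The main new tool is a measure-preserving injection that slides ranks along an alternating path. It controls the loss caused by odd cycles of all lengths greater than three at once.
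\end{abstract}

\section{Introduction}

In the \emph{oblivious matching} problem, an algorithm knows the vertices of a graph but not its edges. It queries pairs of free vertices and must match any queried pair that is an edge. Every maximal matching gives a $1/2$-approximation, and Aronson, Dyer, Frieze, and Suen~\cite{ADFS} first showed that randomization does better. The strongest known guarantees come from the \ranking{} algorithm of Karp, Vazirani, and Vazirani~\cite{KVV}, run with a single random order of all vertices.

\paragraph{General Graphs.}
Chan, Chen, Wu, and Zhao~\cite{CCWZ} proved a ratio of $0.523$ for \ranking{}. This was raised to $0.526$ by Chan, Chen, and Wu~\cite{CCW}, to $0.5469$ by Derakhshan, Roghani, Saneian, and Yu~\cite{DRSY}, and to $0.560$ by Derakhshan and Yu~\cite{DY}. The last paper is the closest to ours. It also treats graphs without short odd cycles, reaching $0.615$ at odd girth $129$.

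\paragraph{Bipartite Graphs.}
Here \ranking{} achieves $1-1/e$ even if one side is ordered adversarially~\cite{KVV}. When both sides are random, its ratio is at least $0.696$~\cite{MY} and at most $0.727$~\cite{KMT}. The lower bounds use the fact that inserting a vertex never harms a neighbor. Odd cycles destroy this property.

\subsection{Our Contribution}

Let $\nu^*(G)$ be the maximum size of a fractional matching of $G$. It is at least the size of a maximum matching.

\begin{theorem}\label{thm:main}
On every graph $G$, \ranking{} outputs a matching of expected size at least $0.635\,\nu^*(G)$. In particular, its approximation ratio on general graphs exceeds $1-1/e$.
\end{theorem}

This also exceeds all the odd-girth bounds reported in~\cite{DY}, with no assumption on the graph. The proof uses no factor-revealing LP. It ends in a few explicit inequalities in one variable, collected in Appendix~\ref{app}.

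A triangle shows that the constant in Theorem~\ref{thm:main} cannot exceed $2/3$. We do not reach $2/3$ and leave it open. We also do not address the fully online bound of~\cite{DY}.

\subsection{Further Related Works}

Tang, Wu, and Zhang~\cite{TWZ} obtain $0.531$ on general graphs when only the decision order is random. With an adversarial decision order, the ratio $0.521$ of Huang et al.~\cite{HKTWZZ} was improved to $0.539$ in~\cite{DY}. On bipartite graphs, Peng and Tang~\cite{PT} recently obtained $0.698$ for an edge-weighted generalization of \ranking{}.

\section{Our Techniques}

We use the randomized primal--dual method~\cite{DJK} with gains that depend on both ranks of a matched pair, as in~\cite{HTWZ,DRSY,DY}. Fix an edge $uv$. The bad event is that $v$ takes a vertex $w$, and the loss of $w$ leaves $u$ unmatched. The papers~\cite{HKTWZZ,TWZ,DY} compensate such a \emph{victim} $u$ with gain from other vertices. We move no gain between vertices. Instead, we charge the bad event to other rank vectors.

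\paragraph{Direct Harm.}
Suppose that $w$ was itself the last option of $u$, so that $u,v,w$ form a triangle. Then we average over the rank of $w$. This builds on the observation of~\cite{DRSY} that a partner can be demoted up to the rank of the \emph{backup}.

\paragraph{Indirect Harm.}
Otherwise the harm travels along a longer alternating path. We move every second vertex of this path up to the rank of the next such vertex. This does not change the matching, and the path can be recovered afterwards. The resulting \emph{sliding lemma} bounds the expected harm in terms of the first edge of the path.

\paragraph{Four Thresholds.}
After these two steps, the bound for the edge $uv$ depends on two numbers per endpoint: the rank up to which it has a partner, and the rank up to which it has a backup. We minimize over these four numbers directly.

\section{Preliminaries}

Each vertex $w$ draws an independent uniform rank $x_w\in(0,1)$, and we ignore events of probability zero. We write $\bar x=1-x$ and $x_+=\max\{x,0\}$, and use $\wedge,\vee$ for minimum and maximum. An integral $\int_a^b$ is zero if $b<a$.

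For a graph $\Gamma$ with ranks, $\R(\Gamma)$ is the output of \ranking{}. Let $\rho_\Gamma(w)$ be the rank of the partner of $w$, or $1$ if $w$ is unmatched. We call $w$ \emph{open at $x$} if $\rho_\Gamma(w)>x$. An edge \emph{blocks} a matching if each endpoint is open at the rank of the other.

\begin{fact}\label{fact:basic}
\begin{enumerate}
\item $\R(\Gamma)$ is the unique matching without a blocking edge. Deleting a matched pair leaves the other pairs unchanged.
\item A vertex inserted into $\Gamma$ at rank $x$ is matched to its lowest-ranked neighbor that is open at $x$ in $\Gamma$. It is unmatched if there is none.
\item \textup{(Alternating path.)} $\R(\Gamma)\oplus\R(\Gamma-w)$ is a path $p_0=w,p_1,p_2,\dots$ with $x_{p_i}<x_{p_{i+2}}$. Inserting $w$ increases $\rho$ at the even vertices $p_2,p_4,\dots$ and decreases it at the odd vertices.
\item \textup{(Backups.)} If $a\ne w$ is matched to $a'$ in $\Gamma$ and unmatched in $\Gamma-w$, then $a$ is unmatched in $\Gamma-a'$.
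\end{enumerate}
\end{fact}

\begin{proof}
\ranking{} scans the edges greedily in lexicographic order of (smaller rank, larger rank). Of two edges at a vertex, the one whose other end has lower rank comes first. The greedy matching is the only one in which every other edge meets an earlier matching edge, which gives (1). For (2), the runs with and without the new vertex agree until it is matched. Parts (3) and (4) are in~\cite[Lemma~4.2, Corollary~5.2, Fact~4.4]{DY}.
\end{proof}

We call the path in (3) the \emph{path of $w$}. Its odd vertices have rank at least $\rho_\Gamma(w)$, so
\begin{equation}\label{eq:del}
\rho_{\Gamma-w}(a)\ge\rho_\Gamma(a)\wedge\rho_\Gamma(w)\qquad\text{for all }a\ne w.
\end{equation}

\section{Thresholds, Backups, and the Sliding Lemma}

Fix an edge $uv$ and let $H=G-u-v$. Every definition and lemma in this and the next two sections also applies with $u$ and $v$ exchanged.

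\subsection{Thresholds and Profiles}

For an induced subgraph $\Gamma$ of $H$, let $T_v(\Gamma)$ be the maximum of $\rho_\Gamma$ over the neighbors of $v$ in $\Gamma$, or $0$ if there are none. Thus $v$, inserted into $\Gamma$ at rank $y$, is matched if and only if $y<T_v(\Gamma)$. Let $w_v$ attain the maximum for $H$, with ties broken by a fixed rule, and put
\[
s_v=T_v(H),\qquad \sigma_v=s_v\wedge T_v(H-w_v).
\]
Both are $0$ if $v$ has no neighbor in $H$. We say that $v$ \emph{covers} $u$ if $\sigma_u<s_u$ and $w_u\in N(v)$. By~\eqref{eq:del}, the maximizer $w_u$ is unique when $\sigma_u<s_u$.

\begin{definition}[Profile]
For $y<s_v$, the \emph{choice} of $v$ at $y$ is its partner $w$ when it is inserted into $H$ at rank $y$. The \emph{profile} of $y$ consists of
\[
b=x_w,\qquad \eta=\rho_H(w)\in(y,s_v],\qquad \tau=T_u(H-w).
\]
The rank $y$ is \emph{fragile} if $T_v(H-w)<y$, that is, if $v$ has no backup. It is \emph{direct} if $w\in N(u)$ and $\tau<\eta$, and \emph{indirect} otherwise. It is \emph{inner} if $y<s_u$ and \emph{outer} if $y>s_u$.
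\end{definition}

\begin{lemma}\label{lem:profile}
\begin{enumerate}
\item A rank $y<s_v$ is fragile if and only if $y>\sigma_v$, and then its choice is $w_v$.
\item Every profile has $\tau\ge\sigma_u$.
\item If $y$ is direct, then $w=w_u$, $\tau=\sigma_u$, and $v$ covers $u$. If $y$ is indirect, then $\tau\ge\eta\wedge s_u$.
\item If $v$ covers $u$, then $\sigma_v\wedge s_u=T_v(H-w_u)\wedge s_u$. If also $w_v\ne w_u$, both sides equal $s_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $y$ is fragile, then by~\eqref{eq:del} its choice is the only neighbor open at $y$. So the choice is $w_v$ and $\sigma_v<y$. Conversely, if $\sigma_v<y$, then by~\eqref{eq:del} only $w_v$ is open at $y$, and $y$ is fragile.

(2) At any rank in $(\tau,s_u)$, the vertex $u$ is matched in $H+u$ but not in $H+u-w$. By Fact~\ref{fact:basic}(4) this rank is fragile for $u$. Now apply (1).

(3) If $y$ is direct, \eqref{eq:del} gives $\rho_H(a)\le\tau<\eta$ for every other neighbor $a$ of $u$, so $w=w_u$. If $y$ is indirect, use the definition when $w=w_u$, and~\eqref{eq:del} with $a=w_u$ otherwise.

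(4) If $w_v=w_u$, this is the definition. Otherwise, by~\eqref{eq:del}, each of these two vertices keeps $\rho\ge s_u$ when the other is deleted.
\end{proof}

The next lemma is a form of the demotion property of~\cite{DRSY}.

\begin{lemma}[Demotion]\label{lem:demote}
Fix $y$, a neighbor $w$ of $v$ in $H$, and the ranks in $H-w$. Then $\rho_H(w)$ is nondecreasing in $c=x_w$. Let $w^+$ be the lowest-ranked neighbor of $v$ open at $y$ in $H-w$, and let $b^+$ be its rank ($\infty$ if there is none). Whenever $\rho_H(w)>y$, the choice at $y$ is $w$ if $c<b^+$ and $w^+$ if $c>b^+$.
\end{lemma}

\begin{proof}
Monotonicity follows from Fact~\ref{fact:basic}(2). It remains to show that a vertex $a$ with $x_a<c$ is open at $y$ in both $H$ and $H-w$ or in neither. If $a$ lies on the path of $w$, it is odd, so $x_a\ge\rho_H(w)>y$. Then $\rho_{H-w}(a)>\rho_H(a)\ge c>x_a>y$.
\end{proof}

\subsection{The Sliding Lemma}

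If $v$ takes $w$, then $u$ loses the interval of ranks $(\tau,s_u)$. We bound this loss for indirect ranks.

\begin{lemma}[Sliding Lemma]\label{lem:slide}
For every $y$ and every measurable $\mu\ge0$, with expectations over the ranks in $H$,
\[
\E\Big[\one\{y<s_v,\ y\text{ indirect}\}\int_\tau^{s_u}\mu(x)\,dx\Big]\le\E\Big[\one\{y<s_v,\ \eta\le\tau\}\,(\eta-y)\,\mu(\tau)\Big].
\]
\end{lemma}

\begin{proof}
Take ranks for which $y$ is indirect, with choice $w_1$, and take $x\in(\tau,s_u)$. Then $w_1\ne w_u$ and $\rho_{H-w_1}(w_u)<\rho_H(w_u)$. So the path of $w_1$ begins
\[
w_1,z_1,w_2,\dots,z_{k-1},w_k=w_u,\qquad k\ge2.
\]
Let $c_i$ be the rank of $w_i$, and let $t_i=\rho_H(w_i)$, which is the rank of $z_i$ for $i<k$. Then
\[
c_1<\dots<c_k,\qquad y<t_1<\dots<t_{k-1}\le\tau<x<t_k=s_u.
\]
With $v$ at rank $y$, the matching $M=\R(H+v)$ contains $vw_1$ and all $z_iw_{i+1}$. Give $z_1,\dots,z_{k-1}$ the new ranks $t_2,\dots,t_{k-1},x$, and record the freed number $\xi=t_1$. Primes refer to the new ranks, and $\rho'$ denotes new partner ranks in $M$. Note that $\rho'(w_i)\le t_i$ for all $i$.

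\medskip\noindent\textbf{The matching is unchanged.} We claim that
\begin{equation}\label{eq:star}
\text{every neighbor $a$ of $w_i$ in $H+v$ with $x'_a<t_i$ has $\rho'(a)\le c_i$.}
\end{equation}
If $a=v$, then $\rho'(a)=c_1$. If $a=z_j$ with $j<k$, then $j<i$ and $\rho'(a)=c_{j+1}\le c_i$. Any other $a$ has not moved, and $\rho_H(a)<c_i$ because $aw_i$ does not block $\R(H)$. So it suffices to show $\rho'(a)\le\rho_H(a)$. This was noted for $a=w_j$. For the remaining $a$ we have $\rho'(a)=\rho_{H-w_1}(a)$, and $a$ is not odd, since the odd vertices beyond $w_k$ have rank at least $t_k$. This proves~\eqref{eq:star}.

Ranks have only increased, so a new blocking edge must contain a vertex whose partner moved, that is, some $w_i$. By~\eqref{eq:star} there is no such edge. Hence $M$ is still the output, and $w_1$ is still the choice.

\medskip\noindent\textbf{The new profile.} The only partner ranks that changed are those of $w_2,\dots,w_k$. The largest of them is $\rho'(w_k)=x>\tau$, so $\tau'=x$. Now insert $w_1$ into $H-w_1$. Its neighbor $z_1$ is open at $c_1$, and by~\eqref{eq:star} no neighbor below $t_1$ is. Thus
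\begin{equation}\label{eq:image}
y<\xi\le\eta'\le\tau'=x.
\end{equation}

\noindent\textbf{The map is injective.} The vertex $z_{k-1}$ is the one of rank $\tau'$. Given $z_i$, compute
\[
\max\{\rho'(a): a\text{ is a neighbor of $z_i$ in $H+v$},\ x'_a<\rho'(z_i)\}.
\]
Each such $a$ had a partner of old rank below $t_i$, since $az_i$ did not block $M$. For $i=1$ these partners have not moved, so the maximum is below $\xi$. For $i\ge2$ their new ranks are at most $t_i$, with equality for $a=w_i$. The maximum is then $t_i>\xi$, the new rank of $z_{i-1}$. So the new ranks and $\xi$ determine $z_{k-1},\dots,z_1$, and hence the old ranks and $x$.

\medskip
On each of finitely many pieces, the map $(\text{old ranks},x)\mapsto(\text{new ranks},\xi)$ permutes coordinates. Being injective, it preserves measure. Integrating $\mu(x)=\mu(\tau')$ and using~\eqref{eq:image} proves the lemma.
\end{proof}

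\section{Gain-Sharing Scheme}

A vertex of rank $x$ matched to a vertex of rank $y$ gains
\[
\tfrac12+\gamma(x,y),\qquad\text{where}\quad \gamma(x,y)=\tfrac13(x-y)\bigl(1-(x\wedge y)\bigr).
\]
Unmatched vertices gain $0$. The gains of a matched pair sum to $1$. Since $\gamma$ decreases in its second argument, a matched vertex of rank $x$ gains at least
\[
J(x)=\tfrac12-\tfrac13\bar x^2>0.
\]
We use the following functions throughout:
\begin{gather*}
r(x)=\frac{1+3x}8,\qquad \omega(x)=J(x)-r(x)=\frac{\bar x(1+8x)}{24},\qquad m(y,x)=\frac{1+y+2x}{16},\\
W(y,z)=\int_y^zJ,\qquad C(y,z)=\int_y^zm(y,x)\,dx,\qquad K(y)=\int_y^1\bar xJ(x)\,dx=\frac{\bar y^2}4-\frac{\bar y^4}{12}.
\end{gather*}
For $z\ge y$ they satisfy
\begin{equation}\label{eq:id}
W(y,z)-(z-y)\,m(y,z)=C(y,z)+\int_y^z\omega\ \ge\ \tfrac12W(y,z).
\end{equation}
The identity follows by differentiating in $z$. The inequality is equivalent to $\int_y^z\omega\ge(z-y)^2/16$, which follows from $\omega(x)\ge\frac38x\bar x$.

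\subsection{Matching Guarantees}

Fix the ranks in $H$. Put $u$ at rank $x$ and $v$ at rank $y$. Let $a=a(x)$ and $b=b(y)$ be the ranks of their choices, with value $\infty$ if there is no choice.

\begin{lemma}\label{lem:outcome}
\begin{enumerate}
\item If $a>y$ and $b>x$, then $u$ is matched to $v$.
\item If $b<x$, and either $a>y$ or $y<x$, then $v$ is matched to its choice $w$. In this case $u$ is matched if and only if $x<\tau$.
\item If $y<x$ and $b<\infty$, then $v$ has a partner of rank at most $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The run on $G$ agrees with the run on $H$ until $u$ or $v$ is matched. So among $uv$ and the two choice edges, the first one scanned is taken. This gives (1), and shows that $vw$ is taken in (2) if $a>y$. If $b,y<x$, insert $u$ into $H+v$. The even vertices of its path have rank at least $x$, so $vw$ survives. Deleting $v$ and $w$ then gives the claim about $u$. For (3), $w$ is still open at $y$ in $H+u$, because a vertex whose partner improves gets one of rank at least $x$.
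\end{proof}

\subsection{The Value of a Rank}

Let $Z(x,y)=\gain(u)+\gain(v)-\frac12$. Our goal is $\E Z\ge0.135$.

Call $(x,y)$ \emph{skew at $v$} if $b<x<y<a<\infty$. At such a point Lemma~\ref{lem:outcome} gives $Z\ge\frac12+\gamma(y,b)-\bar x^2/3$. We add $(\bar x^2/3-\gamma(y,b))_+$ to $Z$ there, and let $\debt_v(y)$ be the integral of this amount over $x$. Points skew at $u$ are treated symmetrically. The corrected function $Z^*$ is at least $\frac12$ at all skew points.

The debt is zero if $b>y$. It is also zero if $w\in N(u)$, since then $a(x)\le b$ for all $x<y$. In general,
\begin{equation}\label{eq:debt}
\debt_v(y)\le\tfrac13\bigl((y\wedge s_u)-b\bigr)_+\,\bar b\,\bar y\le\bar y\,\gamma(y,b)_+,
\qquad \debt_v(y)\le\tfrac19\bar b\,\bar y^2.
\end{equation}
The first bound holds because the integrand is at most $\bar b\bar y/3$. For the second, let $z=\sqrt{\bar b(y-b)}$, so that $\bar b-z=\bar b\bar y/(\bar b+z)$. Then
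\[
3\,\debt_v(y)\le\int_z^{\bar b}(t^2-z^2)\,dt=\tfrac13(\bar b-z)^2(\bar b+2z)\le\tfrac13\bar b\,\bar y^2.
\]

Fix $y<s_v$. For $y<x<b$ we have $Z^*\ge\frac12$. For $x>y\vee b$ we have $Z^*\ge\gamma(y,b)+J(x)\one\{x<\tau\}$. If $b>y$, then $\frac12(b-y)+\bar b\gamma(y,b)=W(y,b)+\frac19(b-y)^3$. Hence
\begin{equation}\label{eq:row}
\int_y^1Z^*(x,y)\,dx\ \ge\ h(b):=\bar y\,\gamma(y,b)_++W(y,b\vee\tau)+\tfrac19(b-y)_+^3.
\end{equation}

Define the \emph{value} of the rank $y$ as
\[
\val_v(y)=\int_{y\wedge s_u}^1Z^*(x,y)\,dx-\debt_v(y)
+\underbrace{\one\{y\text{ indirect}\}\int_\tau^{s_u}m(y,x)\,dx}_{\text{credit}}
-\underbrace{\one\{\eta\le\tau\}(\eta-y)\,m(y,\tau)}_{\text{payment}}.
\]
The segments over which $Z^*$ is integrated, for $u$ and $v$ together, partition the unit square minus the rectangle $\{x>s_u,\ y>s_v\}$. On that rectangle $Z=\frac12$. The debts cancel the corrections. By Lemma~\ref{lem:slide}, the expected credit is at most the expected payment. Therefore
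\begin{equation}\label{eq:total}
\E Z\ge\E\Big[\tfrac12\bar s_u\bar s_v+\int_0^{s_u}\val_u+\int_0^{s_v}\val_v\Big].
\end{equation}

An indirect inner rank has $\tau>y$ by Lemma~\ref{lem:profile}(3). For such a rank, \eqref{eq:id} gives
\begin{equation}\label{eq:I}
W(y,\tau)+\text{credit}-\text{payment}\ \ge\ I:=C(y,\tau\vee s_u)+\int_y^\tau\omega+(\tau-\eta)_+\,m(y,\tau).
\end{equation}
In particular $\val_v(y)\ge I$, by~\eqref{eq:debt} and~\eqref{eq:row}.

\section{Approximating With Profiles}

We now replace each value by an explicit target. Define
\begin{align*}
F(y)&=0.18\,(0.9-y),\qquad \varphi(x)=r(x)\wedge\bar xJ(x),\\
L(y,\sigma,s)&=\int_y^{(y+\sigma)/2}\varphi+\frac{s-\sigma}{16}\min\{1+y+\sigma+s,\ 3(2-y-s)\},\\
P(y,s)&=F(s)+\tfrac15(y-s)(\bar s-0.15),\\
P_0(y,s)&=\tfrac13\bar s^2(y-s)-\frac3{8\bar s}\Big(\frac{\bar s^2+2\bar s(y-s)}3-\frac12\Big)_+^2,\\
P_1(y,s)&=P(y,s)-\tfrac1{18}\bar y^2-(0.004+0.02\,\bar y)\,\one\{s<\tfrac14\}.
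\end{align*}
We will use that
\begin{equation}\label{eq:gap}
\bar xJ(x)-r(x)=\tfrac1{24}+\tfrac x8-x^2+\tfrac{x^3}3\quad\text{is at most $0.05$ on $[0,0.3]$ and negative on $[0.3,1]$.}
\end{equation}
The \emph{target} $\tar_v(y)$ of a rank $y<s_v$ is given by the following table. Ranks of type~3 are indirect, by Lemma~\ref{lem:profile}(3).

\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|l|l|}
\hline
Type & Rank $y$ & $\tar_v(y)$\\\hline
1 & inner, not fragile, and $v$ covers $u$ & $L(y,\sigma_v\wedge s_u,s_u)+\int_y^{\sigma_u}\omega$\\
2 & inner, fragile, and direct & $F(y)+\int_y^{\sigma_u}\omega$\\
3 & any other inner rank & $I+\one\{y\text{ fragile}\}\,(K(\tau)+\bar y^4/36)$\\
4 & outer, not fragile & $P_0(y,s_u)$\\
5 & outer, fragile & $P_1(y,s_u)$\\\hline
\end{tabular}
\end{center}

\begin{lemma}\label{lem:target}
For every $y$, $\ \E\bigl[\one\{y<s_v\}(\val_v(y)-\tar_v(y))\bigr]\ge0$.
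\end{lemma}

We prove this separately on the events that $y$ is fragile, of type~1, not fragile of type~3, and of type~4. The third case is already settled by~\eqref{eq:I}.

\subsection{Tail Averages}

A \emph{tail average} of a function on $[0,1]$ is its mean over some interval $(\ell,1)$. For a nondecreasing function, the smallest one is at $\ell=0$.

\begin{lemma}\label{lem:tail}
Let $\tau\ge y$. Every tail average of the function $h$ in~\eqref{eq:row} is at least each of
\[
\text{\textup{(a)}}\ W(y,\tau)+K(\tau)+\frac{\bar y^4}{36},\qquad
\text{\textup{(b)}}\ F(y)+\int_y^\tau\omega,\qquad
\text{\textup{(c)}}\ F(y)-\frac{\bar y^4}{18}+\frac{W(y,\tau)}2.
\]
Bound \textup{(a)} holds even without the first term of $h$.
\end{lemma}

\begin{proof}
Without its first term, $h$ is nondecreasing and has mean (a). This mean equals $K^*+\int_y^\tau xJ(x)\,dx$, where $K^*=\bar y^2/4-\bar y^4/18$.

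\medskip\noindent\textbf{Case $y\le0.3$.} By~\eqref{eq:gap}, $\int_y^\tau(xJ-\omega)\ge-0.05(0.3-y)$. Also $K^*-0.05(0.3-y)\ge F(y)$, since this holds at $\bar y=0.7$ and $dK^*/d\bar y\ge0.27$ on $[0.7,1]$. This gives (b). For (c), use $\int_y^\tau(x-\frac12)J\ge-\frac14(\bar y-\frac12)^2$ and $\bar y/4-1/16\ge F(y)$.

\medskip\noindent\textbf{Case $y\ge0.3$.} Write $W=W(y,\tau)$, and write the claimed bound as $\lambda+\Pi$, where $\Pi=\int_y^\tau\omega$ in (b) and $\Pi=W/2$ in (c). Put $R=W-\Pi\ge0$. If $R\ge\lambda$, then $h\ge\lambda+\Pi$ pointwise. So assume $R<\lambda$. As $h$ is nondecreasing on $[y,1]$, we may take $\ell=y-d$ with $d\ge0$.

From $d^2\ge1.2(d-0.3)$ and $d^3\ge0.6075(d-0.3)$ we get
\[
\int_\ell^y\bar y\gamma(y,c)\,dc=\frac{\bar y^2d^2}6+\frac{\bar yd^3}9\ge(0.2\bar y^2+0.0675\bar y)(d-0.3)_+\ge F(y)(d-0.3)_+.
\]
Since $\lambda-R\le F(y)$, this implies $\int_\ell^y(h-\lambda-\Pi)\ge-0.3(\lambda-R)$. Since $J\le\frac12$, we also have
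\[
\int_y^1h=K^*+\int_y^\tau\bigl(W-W(y,c)\bigr)\,dc\ge K^*+W^2.
\]
Together,
\[
\int_\ell^1(h-\lambda-\Pi)\ge\bigl[K^*-(\bar y+0.3)\lambda\bigr]+\bigl[0.3R-\bar y\Pi+W^2\bigr].
\]
In (b), the first bracket is nonnegative by (A1) of the appendix. So is the second, because $3r-7\omega=(4x-1)(7x-1)/12\ge0$ for $x\ge0.3$. In (c), the first bracket is at least $(\bar y+0.3)\bar y^4/18$ and the second is at least $-(\bar y-0.3)_+^2/16$. Their sum is nonnegative by (A2).
\end{proof}

\begin{lemma}\label{lem:tail2}
Let $\tau\le y$. Every tail average of $\tilde h(c)=\frac12(c-\tau)_++\bigl(1-(c\vee\tau)\bigr)\gamma(y,c)$ is at least $P(y,\tau)$.
\end{lemma}

\begin{proof}
The function $\gamma(y,c)$ is concave in $y$ and $P(y,\tau)$ is linear in $y$. So it suffices to treat $y=\tau$ and $y=1$. The first case is Lemma~\ref{lem:tail}(b). For $y=1$ and $\ell\ge\tau$, the tail average is $\bar\tau/2-\bar\ell/4+\bar\ell^3/12$, which is smallest at $\ell=\tau$. For $\ell\le\tau$ it is
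\[
\frac{\bar\tau^2/4-\bar\tau^4/36}{\bar\ell}+\frac{\bar\tau\bar\ell^2}9\ge\Big(\frac3{64}\bar\tau^5\Big(1-\frac{\bar\tau^2}9\Big)^2\Big)^{1/3}\ge P(1,\tau),
\]
by the AM--GM inequality and (A3).
\end{proof}

\subsection{Lower Bound for Fragile Ranks}

Fix $w\in N(v)\setminus\{u\}$ and ranks in $H-w$ with $T_v(H-w)<y$. By Lemma~\ref{lem:demote}, $y$ is fragile with choice $w$ exactly when $c=x_w$ lies in an interval $(\ell,1)$. These families partition the event that $y$ is fragile, and $\tau$ is constant on each family.

By~\eqref{eq:debt}, the debt is at most
\[
d(c)=\one\{w\notin N(u)\}\,\min\{\bar y\gamma(y,c)_+,\ \bar c\bar y^2/9\}.
\]
Every tail average of $d$ is at most $\int_0^y\bar c\bar y^2/9\,dc=(\bar y^2-\bar y^4)/18$. Also, by Lemma~\ref{lem:outcome},
\begin{equation}\label{eq:help}
Z(x,y)\ge J(x)+\gamma(y,x)=\tfrac12-\tfrac13\bar x\bar y\qquad\text{for }s_u<x<y\wedge\tau.
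\end{equation}

First suppose that $w\notin N(u)$ and $\tau<y$. Then~\eqref{eq:del} gives $s_u\le\tau$ throughout the family. So $y$ is outer and makes no payment, and $\int_\tau^1Z\,dx\ge\tilde h(c)$. In the resulting lower bound for the value, we replace $\tilde h(c)-d(c)$ by its average over the family. This does not change the expectation.

In every other family we use~\eqref{eq:row} and replace $h(c)-d(c)$ by its average. A member of type~2 then reaches its target by Lemma~\ref{lem:tail}(b) applied to $\tau\vee y$, since it has no debt and no payment. A member of type~3 reaches its target by Lemma~\ref{lem:tail}(a) and~\eqref{eq:I}. An outer member has $w\notin N(u)$, hence $\tau>y$. By~\eqref{eq:id} it pays at most $W(y,\tau)/2$, and we apply Lemma~\ref{lem:tail}(c).

With Lemma~\ref{lem:tail2} and~\eqref{eq:help}, every outer member of either kind of family is thus left with at least
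\[
P(y,z)-\frac{\bar y^2}{18}+\int_{s_u}^z\Big(\frac12-\frac{\bar x\bar y}3\Big)dx
=P(y,s_u)-\frac{\bar y^2}{18}-\int_{s_u}^z\Big(\frac{2\bar x-\bar y}5+\frac{\bar x\bar y}3-0.35\Big)dx,
\]
where $z=y\wedge\tau$. The last integrand is negative for $\frac14\le x\le y$. It is linear in $x$, and its positive part has integral at most
\[
\frac{(0.05+2\bar y/15)^2}{0.8+2\bar y/3}\le0.004+0.02\,\bar y.
\]
This gives the target $P_1(y,s_u)$.

\subsection{Lower Bound for Type 1}

\begin{lemma}\label{lem:L}
For $y\le\sigma\le s$ we have $L(y,\sigma,s)\le\int_y^{s-(\sigma-y)/2}\varphi$. For fixed $\sigma\ge y$, the function $\lambda(s)=L(y,\sigma\wedge s,s)$ satisfies $\lambda(y)=0$ and $0\le\lambda'(s)\le m(y,s)$ almost everywhere.
\end{lemma}

\begin{proof}
Since $\varphi$ is concave, its mean over $[(y+\sigma)/2,\ s-(\sigma-y)/2]$ is concave in $(y,\sigma,s)$. We must show that this mean is at least $\frac1{16}\min\{1+y+\sigma+s,3(2-y-s)\}$. That function is linear on each side of the plane $4y+\sigma+4s=5$. So it suffices to check the vertices of the two pieces of the simplex, where~\eqref{eq:gap} gives:
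\[
\begin{array}{c|cccccc}
(y,\sigma,s)&(0,0,0)&(0,0,1)&(0,1,1)&(1,1,1)&(\frac59,\frac59,\frac59)&(\frac15,\frac15,1)\\\hline
\text{mean at least}&1/8&0.15&5/24&0&0.19&0.151\\
\text{required}&1/16&1/8&3/16&0&1/6&0.15
\end{array}
\]
For $s<\sigma$ we have $0\le\lambda'(s)=\frac12\varphi(\frac{y+s}2)\le\frac12r(\frac{y+2s}3)=m(y,s)$. For $s>\sigma$,
\[
\lambda(s)=\lambda(\sigma)+\int_\sigma^sm(y,x)\,dx-\tfrac1{16}(s-\sigma)(4y+\sigma+4s-5)_+,
\]
so $\lambda'\le m$. Here $\lambda'$ equals $m(y,s)$ or $\frac3{16}(2-y+\sigma-2s)$, and both are nonnegative.
\end{proof}

Fix a common neighbor $w$ of $u$ and $v$, and ranks in $H-w$ with $\sigma:=T_v(H-w)>y$. Let $z=y\vee T_u(H-w)$, and let $s(c)=\rho_H(w)$ when $x_w=c$. By~\eqref{eq:del} and Lemma~\ref{lem:profile}, $y$ has type~1 with $w_u=w$ exactly when $s(c)>z$. This holds on an interval $(\ell,1)$, and these families partition type~1. On the family, $s_u=s(c)$ and the target is $\lambda(s(c))+\int_y^z\omega$.

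Take $w^+$ and $b^+$ from Lemma~\ref{lem:demote}. For $c>b^+$ the choice is $w^+\ne w_u$, so $y$ is indirect. Its value is at least $I$, which is at least the target because $\lambda(s)\le C(y,s)$. We may therefore assume $\ell<b^+$. Put
\[
s^*=\max_{c<b^+}s(c),\qquad \sigma^*=\sigma\wedge s^*,\qquad Q=W(y,s^*)-(\sigma^*-y)\,m(y,s^*).
\]

For $c<b^+$ the rank $y$ is direct and makes no payment, so its value is at least $W(y,c\vee z)$.

For $c>b^+$ we claim that $\eta\le\sigma$ and $\tau\ge s^*$. The vertex $w^+$ is not even on the path of $w$, so $\eta\le\rho_{H-w}(w^+)\le\sigma$. Next, give $w$ a rank $c_0<b^+$ with $s(c_0)=s^*$. Then $w$ is not even on the path of $w^+$, so $\rho_{H-w^+}(w)\ge s^*$. Demoting $w$ to $c$ preserves this inequality, which proves the claim. By~\eqref{eq:I} and~\eqref{eq:id}, the value is at least
\[
C(y,s(c))+\int_y^{s^*}\omega+(s^*-\sigma^*)\,m(y,s^*)=Q+C(y,s(c))-C(y,s^*).
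\]

By Lemma~\ref{lem:L}, in both ranges of $c$ the value minus the target is at least
\[
f(c)=\min\{W(y,c\vee z),\,Q\}-\int_y^z\omega-\lambda(s^*).
\]
This function is nondecreasing, so it suffices to show $\int_0^1f\ge0$. Let $\beta=s^*-(\sigma^*-y)/2$, so that $\lambda(s^*)\le\int_y^\beta\varphi$. We have $Q\ge W(y,\beta)$, because
\[
\int_\beta^{s^*}J\ge\frac{\sigma^*-y}2\,r\Big(s^*-\frac{\sigma^*-y}4\Big)\ge(\sigma^*-y)\,m(y,s^*).
\]
If $z\le\beta$, then $\int_0^1f\ge\int_y^zr+\int_z^\beta\bar xJ-\lambda(s^*)\ge0$. If $z>\beta$, then $f\ge\min\{\int_y^zr,\ C(y,s^*)\}-\lambda(s^*)\ge0$ pointwise.

\subsection{Lower Bound for Type 4}

Write $s=s_u$. By~\eqref{eq:id}, the term $W(y,b\vee\tau)$ in~\eqref{eq:row} covers the payment. If $b>y$, the value is at least $(y-s)/2\ge P_0(y,s)$. If $b<s$, then by~\eqref{eq:debt} it is at least
\[
\bar s\,\gamma(y,b)-\tfrac13(s-b)\bar b\bar y\ge\bar s\,\gamma(y,s)\ge P_0(y,s).
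\]
If $b=s+d$ with $0\le d\le y-s$, there is no debt, and the value is at least
\[
\frac d2+\frac{(\bar s-d)^2(y-s-d)}3\ge\frac{\bar s^2(y-s)}3-d\Big(\frac{\bar s^2+2\bar s(y-s)}3-\frac12\Big)+\frac{2\bar sd^2}3\ge P_0(y,s).
\]
This completes the proof of Lemma~\ref{lem:target}.

\section{Minimizing Over the Thresholds}

\begin{lemma}\label{lem:final}
For almost all ranks in $H$,
\[
\Theta:=\tfrac12\bar s_u\bar s_v+\int_0^{s_u}\tar_u+\int_0^{s_v}\tar_v\ \ge\ 0.135.
\]
\end{lemma}

The proof uses three integrals:
\begin{gather*}
\Omega(\sigma):=\int_0^\sigma\!\!\int_y^\sigma\omega=\int_0^\sigma x\,\omega(x)\,dx=\frac{\sigma^2}{48}+\frac{7\sigma^3}{72}-\frac{\sigma^4}{12},
\qquad \mathcal C(\sigma):=\int_0^\sigma C(y,\sigma)\,dy=\frac{\sigma^2}{32}+\frac{5\sigma^3}{96},\\
\int_0^\sigma L(y,\sigma,\sigma)\,dy=\int_0^\sigma\varphi(x)\min\{x,\sigma-x\}\,dx\ge\Phi(\sigma):=\frac{\sigma^2}{24}+\frac{\sigma^3}{16}-\frac{7\sigma^4}{96}+\frac{\sigma^5}{64}-0.00115.
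\end{gather*}
For the last bound, write $\varphi=\bar xJ-(\bar xJ-r)_+$ and use $\int_0^1x(\bar xJ-r)_+\,dx<0.00115$. Lemma~\ref{lem:L} gives $\Phi\le\mathcal C$.

\subsection{Each Endpoint Covers the Other}

In this case $w_u=w_v$, $s_u=s_v=:s$, and $\sigma_u,\sigma_v<s$. All ranks have type~1 or~2. Integrating the targets gives $\Theta\ge0.135+A(\sigma_u)+A(\sigma_v)$, where
\begin{align*}
A(\sigma)={}&\frac{\bar s^2}4+\Phi(\sigma)+\Omega(\sigma)+\int_\sigma^sF+\frac{\sigma(s-\sigma)(1+s+\frac32\sigma)}{16}\\
&-\frac{(s-\sigma)(5\sigma+4s-5)_+^2}{128}-0.0675\\
={}&A_0-A_1\bar s+A_2\bar s^2-\frac{(\bar\sigma-\bar s)(5\sigma-1-4\bar s)_+^2}{128},
\end{align*}
with
\[
A_0=0.00335-0.037\sigma+0.12125\sigma^2+\tfrac{19}{288}\sigma^3-\tfrac5{32}\sigma^4+\tfrac1{64}\sigma^5,
\]
$A_1=\frac3{16}\sigma+\frac1{32}\sigma^2-0.018$, and $A_2=0.16+\frac1{16}\sigma$. We show $A(\sigma)\ge0$.

\medskip\noindent\textbf{Case $\sigma\le1/4$.} The last three terms of $A_0$ sum to at least $0.026\sigma^3\ge\bar\sigma(5\sigma-1)_+^2/128$. Also $A_1\le0.196\sigma-0.018$ and $A_2\ge0.16$. Minimizing over $\bar s$ gives
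\[
A(\sigma)\ge0.00284375-0.025975\sigma+0.061225\sigma^2>0.
\]

\noindent\textbf{Case $\sigma\ge1/4$.} Replacing the squared positive part by the full square gives $A(\sigma)\ge B_0-B_1\bar s+B_2\bar s^2+\bar s^3/8$, where
\[
B_0=A_0-\frac{\bar\sigma(5\sigma-1)^2}{128},\qquad B_1=A_1-\frac{(5\sigma-1)(7-3\sigma)}{128},\qquad B_2=0.0975-\frac\sigma8.
\]
For $\sigma\le3/4$, use $\bar s^3/8\ge0.05\bar s^2-0.005\bar s$. The resulting quadratic in $\bar s$ is nonnegative by (A4). For $\sigma\ge3/4$ we have $B_0\ge0.011$, and $\bar s\le\bar\sigma$ gives $B_1\bar s\le0.01$ and $B_2\bar s^2\ge-0.001$.

\subsection{Some Endpoint Does Not Cover the Other}

A vertex covering the other has at least as large a threshold. So we may name the endpoints such that $s:=s_u\le t:=s_v$ and $u$ does not cover $v$. Put $\theta=s\vee\sigma_v$.

All ranks of $u$ have type~3. If $v$ covers $u$, then $\sigma_v\ge s$. Indeed, this is Lemma~\ref{lem:profile}(4) if $w_v\ne w_u$, and if $w_v=w_u$ it holds because $u$ does not cover $v$. Hence every fragile inner rank of either endpoint has type~3, and it has $\tau\ge s$ by Lemma~\ref{lem:profile}(3).

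A rank $x$ of $u$ has $\eta\le s$ and $\tau\ge\sigma_v$. So
\begin{equation}\label{eq:urow}
I\ge C(x,s)+\int_x^{\tau\wedge s}\omega+\int_s^tm(x,y)\,dy+\int_s^\tau\Big(\omega(y)+m(x,y)+\frac{y-s}8\Big)dy.
\end{equation}
Likewise, a type~3 rank $y$ of $v$ has $I\ge C(y,s)+\int_y^{\tau\wedge s}\omega+\int_s^\tau(\omega(x)+m(y,x))\,dx$.

In both bounds, the last integrand at a point $z\ge0.45$ is at least $\omega(z)+(1+2z)/16\ge-K'(z)$. Also $K(0.45)>0.06$. It follows that the target of a fragile inner rank $z$ is at least the corresponding bound with $\tau$ replaced by $\theta$, plus a \emph{bonus}
\[
\kappa+\bar z^4/36,\qquad\text{where }\kappa=K(\theta)\wedge0.06.
\]

\paragraph{The Two Accounts.}
For $p\in\{u,v\}$ we form an account from three contributions:
\begin{itemize}
\item the terms $C(\cdot,s)$ or $L(\cdot,s,s)$ of the inner ranks of $p$;
\item the bonuses of these ranks;
\item the amount $\Omega(\sigma_p\wedge s)$, taken from the $\omega$-terms of the other endpoint.
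\end{itemize}
The third contribution is available by Lemma~\ref{lem:profile}(2). If the inner ranks of $p$ have type~3, then (A5) shows that its account is at least
\begin{equation}\label{eq:acc}
\mathcal C(s)+\Omega(s)-\Lambda(s,K(\theta)),\qquad
\Lambda(s,k):=\int_0^s\Big(\min\Big\{\frac{x-0.16}6,\ 0.06\Big\}-k\Big)_+dx.
\end{equation}

We use~\eqref{eq:acc} for one endpoint and show that the other has at least $\Phi(s)+\Omega(s)$. If $\sigma_v\ge s$, this is immediate for $v$. Otherwise all inner ranks have type~3 and $\theta=s$, and we take the endpoint $p$ with the larger $\sigma_p$. The terms $\int_z^s\omega$ of its fragile ranks $z$ are still unused. With them, its account is at least
\[
\mathcal C(s)+\Omega(s)-\int_{\sigma_p}^s\bigl(\sigma_p\,\omega(x)-\kappa\bigr)dx
\ge\mathcal C(s)+\Omega(s)-\frac{(0.106s-\kappa)_+^2}{0.424},
\]
since $\omega\le0.106$. The last term vanishes for $s\le\frac12$. For $s\ge\frac12$ it is at most $\mathcal C(s)-\Phi(s)$, by (A6).

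\paragraph{The Remaining Terms.}
Integrate the last two terms of~\eqref{eq:urow}, with $\theta$ in place of $\tau$, over $x<s$. Add the targets of the outer ranks of $v$. With
\[
q_0(y)=P_0(y,s)+sJ(y)-\frac{s^2}{16},\qquad q_1(y)=P_1(y,s)+\frac{s(1+2y+s/2)}{16},
\]
we obtain
\begin{equation}\label{eq:master}
\Theta\ge\Psi(s)-\Lambda(s,K(\theta))+\int_s^\theta q_0+\int_\theta^tq_1+\int_t^1\frac{\bar s}2\,dy,
\end{equation}
where
\[
\Psi(s)=\Phi(s)+\mathcal C(s)+2\Omega(s)=\tfrac{11}{96}s^2+\tfrac{89}{288}s^3-\tfrac{23}{96}s^4+\tfrac1{64}s^5-0.00115.
\]
Without the last terms of $P_0$ and $P_1$, the difference $q_0-q_1$ equals $\alpha_0+\alpha_1\bar y+\alpha_2\bar y^2$, where
\[
\alpha_0=\frac{\bar s(\bar s-0.3)^2}3+\frac{5s}{16}-\frac{3s^2}{32}-F(s),\qquad
\alpha_1=\frac s8-\frac{(\bar s-0.3)^2}3,\qquad \alpha_2=\frac1{18}-\frac s3.
\]

\noindent\textbf{Case $s\le0.35$.} In this range $\alpha_0$ is convex in $s$, and $\alpha_1$ and $\alpha_1+\alpha_2$ are increasing. Evaluating them at $0$, $\frac14$, and $0.35$ gives
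\[
q_0-q_1\le\begin{cases}0.01-0.044\,\bar y^2,&s<\frac14,\\ 0.0067+0.196(s-\frac14)-0.058\,\bar y^2,&s\ge\frac14.\end{cases}
\]
Hence $\int_s^1(q_0-q_1)_+\le0.0032+0.09(s-\frac14)_+$. Moreover, $q_0\le\bar s^3/3+s/2\le\bar s/2$ and $\Lambda\le(s-0.16)_+^2/12$. Integrating $q_0$ over $(s,1)$, we conclude from~\eqref{eq:master} that
\begin{equation}\label{eq:small}
\begin{split}
\Theta\ge{}&\Psi(s)+\frac{\bar s^4}6+\frac{s\bar s}2-\frac{s\bar s^3}9-\frac{s^2\bar s}{16}-\frac{3(\bar s^2-\frac12)_+^3}{16\bar s^2}\\
&-\frac{(s-0.16)_+^2}{12}-0.0032-0.09\bigl(s-\tfrac14\bigr)_+.
\end{split}
\end{equation}
This is at least $0.135$ by (A7).

\medskip\noindent\textbf{Case $s\ge0.35$.} Now the last terms of $P_0$ and $P_1$ vanish. We have $-K'(y)\le\bar y/2$, and $6K(y)\ge1.36\bar y^2$ whenever $K(y)<0.06$. Therefore
\[
\Lambda(s,K(\theta))\le\Lambda(s,K(s))+\int_s^\theta D,\qquad D(y)=\tfrac12\bar y\,(s-0.16-1.36\bar y^2)_+.
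\]
We claim that $q_0-q_1\ge D$ whenever $\bar y\le\bar s$. At $s=0.35$ we have
\[
q_0-q_1\ge0.0254+0.0029\bar y-0.0612\bar y^2.
\]
This is positive for $\bar y\le0.65$ and exceeds $0.017$ for $\bar y\le0.38$, while $D\le0.014$ and $D=0$ for $\bar y\ge0.38$. For fixed $y$, the derivative of $q_0-q_1$ in $s$ is at least $0.234+0.358\bar y-\bar y^2/3\ge\bar y/2$. That of $D$ is at most $\bar y/2$. This proves the claim, so
\[
\Theta\ge\Psi(s)-\Lambda(s,K(s))+\int_s^1\min\{q_1(y),\ \bar s/2\}\,dy.
\]
The function $q_1$ is increasing and concave in $y$. There are three ranges.

\begin{itemize}
\item For $s\le0.6$ we have $q_1(1)\le\bar s/2$. Thus $\Theta\ge U(s)-\Lambda(s,K(s))$, where
\[
U(s)=\Psi(s)+0.165\bar s^2-0.018\bar s+\tfrac{11}{135}\bar s^3+\tfrac1{32}s\bar s(4+3s).
\]
This polynomial is convex on $[0.35,0.6]$. For $s\le0.5$ we have $\Lambda=0$, and the tangent at $0.44$ suffices: $U(0.44)>0.1355$ and $0<U'(0.44)<0.002$. For $s\ge0.5$ we have $U(s)\ge0.137+0.046(s-0.5)$, while $\Lambda\le(s-0.16-6K(s))_+^2/12\le0.43(s-0.5)^2$.

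\item For $0.6\le s\le0.7$ we have $q_1(s)\ge0.138$ and $q_1(1)\ge\bar s/2-0.003$. By concavity, the integral is at least $\frac12\bar s(0.135+\bar s/2)$.

\item For $s\ge0.7$ we have $q_1\ge0.15\ge\bar s/2$, so the integral is $\bar s^2/2$.
\end{itemize}
In the last two ranges $\Lambda(s,K(s))=(0.06-K(s))(s-0.34-3K(s))$, and (A8) gives $\Theta\ge0.135$. This completes the proof of Lemma~\ref{lem:final}.

\section{Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:total} and Lemmas~\ref{lem:target} and~\ref{lem:final}, every edge $uv$ satisfies
\[
\E[\gain(u)+\gain(v)]=\tfrac12+\E Z\ge0.635.
\]
Gains are nonnegative and sum to $|\R(G)|$. So for every fractional matching $(f_{uv})$,
\[
\E|\R(G)|=\sum_v\E[\gain(v)]\ge\sum_{uv}f_{uv}\,\E[\gain(u)+\gain(v)]\ge0.635\sum_{uv}f_{uv}.\qedhere
\]
\end{proof}

\appendix
\section{Inequalities in One Variable}\label{app}

All decimals in the statements below are exact. After splitting at the positive parts and clearing denominators, each statement is a polynomial inequality in one variable on an interval. To help the reader check them, we give a short certificate or record where the inequality is tightest.

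\begin{enumerate}
\item[(A1)] $z^2/4-z^4/18\ge0.18(z+0.3)(z-0.1)$ on $[0,0.7]$.

Eighteen times the difference is $(z-0.3)^2(0.7-z)(z+1.3)+0.08(z-0.3)^2+0.0081$.

\item[(A2)] $8(z+0.3)z^4\ge9(z-0.3)^2$ for $z\ge0.3$.

By AM--GM, $z^5\ge0.78(z-0.3)^2$ and $z^4\ge1.44(z-0.3)^2$.

\item[(A3)] $\frac3{64}z^5(1-z^2/9)^2\ge(0.2z^2+0.15z-0.018)^3$ on $[0,1]$.

The cube roots are closest at $z=1$, where they are $1/3$ and $0.332$.

\item[(A4)] $4B_0(B_2+0.05)\ge(B_1+0.005)^2$ for $\sigma\in[\frac14,\frac34]$.

The ratio of the two sides is smallest at $\sigma=\frac34$, where it exceeds $1.28$.

\item[(A5)] $x\omega(x)-\bar x^4/36\le\min\{(x-0.16)/6,\ 0.06\}$ on $[0,1]$.

The maximum of $x\omega(x)$ is below $0.059$. For the other bound, $72$ times the difference is $0.08+x-9x^2+16x^3+2x^4$. Its minimum, near $x=0.289$, exceeds $0.017$.

\item[(A6)] $\mathcal C(s)-\Phi(s)\ge(0.106s-K(s))_+^2/0.424$ on $[\frac12,1]$.

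The difference is smallest near $s=0.77$, where it is about $0.0005$.

\item[(A7)] The right-hand side of~\eqref{eq:small} is at least $0.135$ on $[0,0.35]$.

On $[0,\frac14]$ its minimum is near $s=0.14$ and exceeds $0.1355$. On $[\frac14,0.35]$ its minimum is at $s=0.35$ and exceeds $0.1352$.

\item[(A8)] Let $V(s)=\Psi(s)-(0.06-K(s))(s-0.34-3K(s))$. Then $V(s)+\frac12\bar s(0.135+\bar s/2)\ge0.135$ on $[0.6,0.7]$, and $V(s)+\bar s^2/2\ge0.135$ on $[0.7,1]$.

The first minimum is at $s=0.7$ and exceeds $0.137$. The second is near $s=0.79$ and exceeds $0.1357$.
\end{enumerate}

\end{document}
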